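\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Exc}{\mathcal{T}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Exceptional times for critical planar percolation under arbitrary exclusion dynamics}
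\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that critical site percolation on the triangular lattice and critical bond percolation on $\Z^2$ have exceptional times with an infinite cluster under every exclusion process whose kernel is doubly stochastic with zero diagonal. The kernel need not be irreducible, translation invariant or symmetric. The Hausdorff dimension of the exceptional times is the same for all such kernels, and equals $31/36$ on the triangular lattice, as conjectured by Garban and Vanneuville for symmetric kernels. We also find the time scale on which crossing events decorrelate, uniformly over symmetric kernels.
\end{abstract}

\section{Introduction}
Let $\I$ be either the set of sites of the triangular lattice $\T$ or the set of edges of $\Z^2$. We call the elements of $\I$ \textit{bits}. The uniform measure $\P$ on $\Omega=\{0,1\}^\I$ is critical percolation, where $1$ stands for open and $0$ for closed. Given a symmetric stochastic matrix $K$ on $\I$ with zero diagonal, consider the exclusion process $(\omega_t)_{t\ge0}$ with generator
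\begin{equation}\label{eq:generator}
Lh(\omega)=\sum_{x,y\in\I}K(x,y)\,\omega(x)(1-\omega(y))\big(h(\omega^{xy})-h(\omega)\big),
\end{equation}
where $\omega^{xy}$ is $\omega$ with the states of $x$ and $y$ exchanged, and $\omega_0$ has law $\P$. This process is stationary, so at any given time there is almost surely no infinite open cluster. We study the set of \textit{exceptional times}
\[ \Exc=\{t\ge 0:\omega_t\text{ has an infinite open cluster}\}. \]

H\"aggstr\"om, Peres \& Steif~\cite{HPS} introduced such questions for the dynamics that resamples each bit independently. For that dynamics, Benjamini, Kalai \& Schramm~\cite{BKS} showed that crossing events are noise sensitive, and Schramm \& Steif~\cite{SS} showed that exceptional times exist on $\T$. Garban, Pete \& Schramm~\cite{GPS} then computed their dimension $31/36$ on $\T$ and proved that they exist on $\Z^2$. A second proof, by differential inequalities, is due to Tassion \& Vanneuville~\cite{TV}.

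The conservative problem was taken up by Broman, Garban \& Steif~\cite{BGS}, who proved that crossing events decorrelate when the range of the exchanges is long enough. Garban \& Vanneuville~\cite{GV} obtained exceptional times for $K(x,y)\propto|x-y|^{-2-a}$ with $a>0$ small ($a<217/816$ on $\T$). They obtained the exact dimension on $\T$ for kernels with logarithmic tails. They conjectured~\cite[Conjecture~1.7]{GV} that exceptional times exist, with dimension $31/36$, for \textit{every} symmetric stochastic $K$ with zero diagonal.

The arguments in~\cite{BGS,GV} rely on the particles spreading out, and for a general kernel they do not spread at all. For instance, $K$ may split $\I$ into adjacent pairs and only exchange states within each pair. Every pair then carries a conserved quantity, and half of the pairs never change.

Let $\theta(p)$ be the probability that the origin lies in an infinite open cluster at parameter $p$, and set
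\[ \beta=\limsup_{\eps\downarrow0}\frac{\log\theta(\frac12+\eps)}{\log\eps}. \]
It is known that $\beta=5/36$ on $\T$~\cite{Kesten,LSW,SW} and that $\beta<1$ on $\Z^2$~\cite{KZ}. Our first result treats all the kernels in the conjecture.

\begin{theorem}\label{thm:symmetric}
Let $K$ be a symmetric stochastic matrix on $\I$ with zero diagonal. Then almost surely $\Exc$ is nonempty and $\dim_H\Exc=1-\beta$. In particular, $\dim_H\Exc=31/36$ on $\T$.
\end{theorem}

This proves the conjecture on $\T$, and its existence part on $\Z^2$. On $\Z^2$ it shows that the value $31/36$ is equivalent to the static identity $\beta=5/36$, which we do not prove.

Let $c_n$ be the indicator of an open left-right crossing of $[0,n]^2$, and let $I_n$ be the expected number of bits that are pivotal for it. Then $I_n\to\infty$, and $I_n=n^{3/4+o(1)}$ on $\T$~\cite{GPS}. Under independent resampling, $c_n$ decorrelates on the time scale $1/I_n$. No symmetric kernel changes this scale, even if it is chosen afresh for each $n$.

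\begin{theorem}\label{thm:crossing}
For each $n$, let $t_n\ge0$ and let $(\omega^n_t)_{t\ge0}$ be the stationary exclusion process of a symmetric stochastic matrix $K_n$ with zero diagonal. Then
\[ \Cov\big(c_n(\omega^n_0),c_n(\omega^n_{t_n})\big)\to0\quad\text{if and only if}\quad t_nI_n\to\infty. \]
\end{theorem}

Both theorems come from a comparison with independent resampling. When there are local conservation laws, the Dirichlet form of resampling is not bounded by a multiple of the Dirichlet form of the exchanges. The main point of this article is that a local bound of this kind does hold for \textit{averages of connection events}. We prove it by modifying a configuration near a pivotal bit, and integrate it along a line in a two-parameter family of dynamics. This combination of local modification and a differential inequality is the method introduced by Menshikov~\cite{Menshikov} and Aizenman \& Grimmett~\cite{AG} to compare critical points. Here it is applied to correlations in time. The sign that monotonicity gives to the discrete derivatives is essential, as it is in~\cite{GPS,TV}.

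\subsection{More general exclusion processes}
Reversibility is not needed for Theorem~\ref{thm:symmetric}. If $K$ is doubly stochastic, meaning that all its rows and columns sum to $1$, then~\eqref{eq:generator} still generates a Feller process that preserves $\P$~\cite[Chap.~VIII]{Liggett}. Our main result is the following, of which Theorem~\ref{thm:symmetric} is a special case.

\begin{theorem}\label{thm:main}
Let $K$ be a doubly stochastic matrix on $\I$ with zero diagonal. Then almost surely $\Exc$ is nonempty and $\dim_H\Exc=1-\beta$.
\end{theorem}

The next example shows how little movement the theorem requires.

\begin{exa}\label{exa:domino}
Identify the sites of $\T$ with $\Z^2$, and let $K$ exchange $(2i,j)$ with $(2i+1,j)$ for all $i,j\in\Z$. Each particle stays forever within one domino, and only the dominoes that contain exactly one particle ever change. Theorem~\ref{thm:main} shows that these flips produce infinite clusters on a set of times of dimension $31/36$. We return to this in Subsection~\ref{sub:pairings}.
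\end{exa}

Section~\ref{sec:main} deduces Theorems~\ref{thm:crossing} and~\ref{thm:main} from one estimate on averages of connection events, Proposition~\ref{prop:exchange}. That estimate is proved for both lattices in Section~\ref{sec:local}. Section~\ref{sec:examples} discusses particular kernels, and the appendix contains a variant of the Birkhoff--von Neumann theorem.

\medskip
\textbf{Notation: }The inner product and norm of $L^2(\P)$ are $\ip{\cdot}{\cdot}$ and $\|\cdot\|$. For $h:\Omega\to\mathbb R$, we put $h^{xy}(\omega)=h(\omega^{xy})$, and $\nabla_xh$ is the value of $h$ with $x$ open minus its value with $x$ closed. The operator $E_U$ averages over the bits in $U$. Thus $\|\nabla_xh\|=2\|h-E_xh\|$ and
\begin{equation}\label{eq:ES}
\|h-E_{U_1\cup\dots\cup U_k}h\|^2\le\sum_{i=1}^k\|h-E_{U_i}h\|^2.
\end{equation}
We write $P_t$ for the semigroup of~\eqref{eq:generator}, and $N_t=\prod_xe^{-t(I-E_x)}$ for that of independent resampling.

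The relation $a\ll b$ means $a\le Cb$, and $a\asymp b$ means $a\ll b\ll a$. The constant $C$ depends only on the lattice and on the exponents $\beta',\gamma$ when these appear. It never depends on $K$.

\section{Proof of the main results}\label{sec:main}
The argument has two stages. After collecting the necessary facts on percolation in Subsection~\ref{sub:prelim}, we compare independent resampling with a dynamics that shuffles disjoint groups of two or three bits (Subsection~\ref{sub:groups}). We then reduce an arbitrary kernel to such dynamics (Subsection~\ref{sub:kernel}). The theorems follow in Subsections~\ref{sub:pfmain} and~\ref{sub:pfcross}.

\subsection{Preliminaries}\label{sub:prelim}
On $\T$, let $d$ be the graph distance and let $H_k(x)=\{y:d(x,y)\le k\}$. On $\Z^2$, call the left or lower endpoint of an edge its base, and let $d(x,y)$ be the $\ell^\infty$ distance between the bases of $x$ and $y$. Let $\Lambda_k(x)$ be the set of vertices within $\ell^\infty$ distance $k$ of the base of $x$. In this case $H_k(x)$ denotes the set of edges with at least one endpoint in $\Lambda_k(x)$.

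\begin{defn}
Let $D$ be a finite subgraph of the lattice and let $\Sigma,\Sigma'$ be sets of vertices of $D$. The indicator $f$ of the event that an open path in $D$ joins $\Sigma$ to $\Sigma'$ is called a \emph{connection event}. We denote the set of bits of $D$ by $V$. A bit $x$ is \emph{regular} if the subgraph of the lattice spanned by $H_9(x)$ is contained in $D$ and has no vertex in $\Sigma\cup\Sigma'$. All other bits of $\I$ are \emph{singular}.
\end{defn}

A set of bits is \textit{pivotal} for $\omega$ if opening all of it gives $f=1$ and closing all of it gives $f=0$. For $Z\subset\I$ we write
\[ \Inf_f(Z)=\sum_{z\in Z}\P(z\text{ is pivotal})=\sum_{z\in Z}\|\nabla_zf\|^2 . \]

We use two connection events. One is $c_n$. The other, $f_R$, is the indicator that an open path joins the origin to the complement of $(-R,R)^2$, where $R\ge100$ and $D$ is the part of the lattice in $[-R-2,R+2]^2$. Let $\alpha_1(R)=\E f_R$, and let $\alpha_4(r)$ be the probability of four alternating arms from distance $1$ to distance $r$.

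\begin{lemma}\label{lem:iid}
\begin{enumerate}
\item If $\beta'>\beta$, then $\ip{f_R}{N_tf_R}\ll(1+t^{-\beta'})\,\alpha_1(R)^2$ for all $t>0$ and all $R$.
\item If $t_nI_n\to\infty$, then $\ip{c_n}{N_{t_n}c_n}-(\E c_n)^2\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (ii) is~\cite[Corollary~1.2]{GPS}. Part (i) is essentially in~\cite[Sect.~9]{GPS}, and we recall how it follows from the Fourier estimate proved there. The convention for the one-arm event does not matter, because $\ip{f}{N_tf}$ is increasing in $f\ge0$ and bounded changes to the radii change $\alpha_1$ by a bounded factor.

Let $W_R(u)=\sum_{|S|<u}\widehat f_R(S)^2$, where $\widehat f_R(S)$ are the Fourier--Walsh coefficients. By~\cite[Theorem~7.3]{GPS},
\[ W_R\big(r^2\alpha_4(r)\big)\ll\alpha_1(R)^2/\alpha_1(r) \]
for $1\le r\le R$. The same bound holds for $r>R$, since $W_R\le\alpha_1(R)$. By Kesten's scaling relations~\cite{Kesten} (see also~\cite{Nolin}), for small $\eps>0$ there is a length $r=r(\eps)$ with $r^2\alpha_4(r)\asymp1/\eps$ and $\alpha_1(r)\asymp\theta(\frac12+\eps)$. Also $\theta(\frac12+\eps)\ge\eps^{\beta'}$ for small $\eps$. Hence $W_R(u)\ll(1+u^{\beta'})\alpha_1(R)^2$ for all $u>0$. It remains to note that
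\[ \ip{f_R}{N_tf_R}=\sum_Se^{-t|S|}\widehat f_R(S)^2=\int_0^\infty te^{-tu}\,W_R(u)\,du.\qedhere \]
\end{proof}

\begin{lemma}\label{lem:boundary}
\begin{enumerate}
\item The singular bits of $f_R$ can be divided into sets $Z_0$ and $Z_1$ with $|Z_0|\ll1$ and $\Inf_{f_R}(Z_1)\ll\alpha_1(R)^2$.
\item The set $Z$ of singular bits of $c_n$ satisfies $\Inf_{c_n}(Z)\ll1$.
\end{enumerate}
\end{lemma}
\begin{proof}
On both lattices, three alternating arms reach distance $r$ within a horizontal or vertical half-plane with probability $O(r^{-2})$; see~\cite[Sect.~2.1]{GV}. Bits outside $V$ are never pivotal.

(i) Let $Z_0$ consist of the singular bits within distance $20$ of the origin. There are $O(R)$ other singular bits in $V$, all at bounded distance from the boundary of the square. If such a bit $z$ is pivotal, then an open path joins the origin to $z$. Moreover, once $z$ is closed, a closed (on $\Z^2$, dual) circuit through $z$ surrounds the cluster of the origin. This gives three alternating arms of length of order $R$, in a half-plane whose boundary is at bounded distance from $z$. So $\Inf_{f_R}(Z_1)\ll R^{-1}$. Finally, $R^{-1}\ll\alpha_1(R)^2$ by the inequality of van den Berg \& Kesten~\cite{BK}.

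(ii) Consider a singular bit of $V$ at distance $k$ from the nearest corner of the square. If it is pivotal, then there are three alternating half-plane arms of length of order $k$. Summing over these bits gives $\Inf_{c_n}(Z)\ll1+\sum_{k\ge1}k^{-2}$.
\end{proof}

The geometry of the lattice enters the rest of this section only through the next proposition, which is proved in Section~\ref{sec:local}. We write a configuration as $(\zeta,\xi)$, where $\zeta\in\{0,1\}^U$ and $\xi\in\{0,1\}^{\I\setminus U}$.

\begin{prop}\label{prop:exchange}
Let $f$ be a connection event, let $x\ne y$ be regular bits and let $U$ be a finite set containing $H_9(x)\cup H_9(y)$. Let $m$ be any probability measure on $\{0,1\}^{\I\setminus U}$ and define $h(\zeta)=\int f(\zeta,\xi)\,dm(\xi)$. Then
\[ \max_\zeta|\nabla_xh(\zeta)|\le2^{|U|+1}\max_\zeta|h(\zeta)-h^{xy}(\zeta)|. \]
\end{prop}

\subsection{The comparison inequality}\label{sub:groups}
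A \textit{grouping} of a finite set $V\subset\I$ is a finite collection $\G$ of disjoint subsets of $\I$, each with two or three elements, whose union contains $V$. The bits in a group may be arbitrarily far apart. For $G\in\G$, let $S_G$ be the orthogonal projection that averages over all permutations of the bits in $G$. Define
\[ A=A_\G=\sum_{G\in\G}(I-S_G),\qquad B=\sum_{G\in\G}(I-E_G). \]
Under $e^{-tA}$ each group is shuffled at rate one, and under $e^{-sB}$ each group is resampled at rate one. All the operators $S_G$ and $E_{G'}$ commute, and $S_GE_G=E_G$.

\begin{theorem}\label{thm:comparison}
There are constants $C_0\ge1$ and $t_0\in(0,1]$, depending only on the lattice, with the following property. Let $f$ be a connection event whose singular bits are divided into a finite set $Z_0$ and a set $Z_1$. Then for every grouping of $V$ and all $t\in[0,t_0]$,
\[ \ip{f}{e^{-tA}f}\le e^{|Z_0|t}\Big(\ip{f}{N_{t/C_0}f}+t\Inf_f(Z_1)\Big). \]
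\end{theorem}

To prove this we run the two dynamics together. For $s,t\ge0$ put
\[ Q_G=\exp\Big(-\tfrac t2(I-S_G)-\tfrac s2(I-E_G)\Big),\qquad g=\prod_{G\in\G}Q_G\,f. \]
Each $Q_G$ is a self-adjoint Markov operator that acts on the bits of $G$ alone. If $U$ is a union of groups, then $Q_U$ and $Q_{U^c}$ denote the products of the $Q_G$ over the groups inside and outside $U$, respectively. Let
\[ \Phi(t,s)=\|g\|^2=\ip{f}{e^{-tA-sB}f},\qquad a_G=\|g-S_Gg\|^2,\qquad b_G=\|g-E_Gg\|^2. \]
Since the operators commute,
\begin{equation}\label{eq:derivatives}
\partial_t\Phi=-\sum_Ga_G,\qquad\partial_s\Phi=-\sum_Gb_G.
\end{equation}

\begin{lemma}\label{lem:differential}
There are constants $C_1\ge1$ and $t_0\in(0,1]$, depending only on the lattice, such that for all $s,t\in[0,t_0]$,
\[ \sum_Gb_G\le C_1\Big(\sum_Ga_G+|Z_0|\,\Phi+\Inf_f(Z_1)\Big). \]
\end{lemma}
\begin{proof}
Let $s,t\le t_0\le1$. The implied constants below do not depend on $t_0$. We shall use the fact that for any function $h$ and any $x,y\in G$,
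\begin{equation}\label{eq:swap}
\|h-h^{xy}\|\le2\|h-S_Gh\|,
\end{equation}
which holds because $S_Gh$ is unchanged by the exchange. There are three kinds of groups.

\textit{Groups that meet $Z_0$.} There are at most $|Z_0|$ of these, and each has $b_G\le\|g\|^2=\Phi$.

\textit{Other groups that contain a singular bit $z$.} Here $z\in Z_1$. Let $h=Q_{G^c}f$, so that $g=Q_Gh$. Then $\|\nabla_zh\|=\|Q_{G^c}\nabla_zf\|\le\|\nabla_zf\|$. For $x\in G$ we have $\|\nabla_x(h^{xz})\|=\|\nabla_zh\|$, and therefore by~\eqref{eq:swap},
\[ \|\nabla_xh\|\le\|\nabla_zh\|+2\|h-h^{xz}\|\le\|\nabla_zf\|+4\|h-S_Gh\|. \]
The operator $Q_G$ is a contraction that commutes with $E_G$, so $b_G\le\|h-E_Gh\|^2$. On the range of $I-S_G$ it is multiplication by $e^{-(s+t)/2}$, so $\|h-S_Gh\|^2=e^{s+t}a_G$. Using~\eqref{eq:ES}, we obtain
\begin{equation}\label{eq:singular}
b_G\ll a_G+\|\nabla_zf\|^2.
\end{equation}

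\textit{Groups of regular bits.} Let $U=U(G)$ be the union of the groups that meet $\bigcup_{x\in G}H_9(x)$. These balls lie in $V$, so $U$ contains them. Note that $|U|\ll1$, and that any given group is contained in $U(G)$ for only $O(1)$ groups $G$.

Let $h=Q_{U^c}f$. The Markov operator $Q_{U^c}$ neither reads nor changes the bits of $U$. Hence, for each fixed configuration outside $U$, the function $h$ has the form considered in Proposition~\ref{prop:exchange}. Apply that proposition to $x\in G$ and any other $y\in G$. The maximum and $L^2$ norms on $\{0,1\}^U$ differ by a bounded factor. So after squaring and integrating over the bits outside $U$, we get $\|\nabla_xh\|\ll\|h-h^{xy}\|$. By~\eqref{eq:ES} and~\eqref{eq:swap},
\begin{equation}\label{eq:forh}
\|h-E_Gh\|\ll\|h-S_Gh\|.
\end{equation}

Next we pass from $h$ to $g=Q_Uh$. The operator $Q_U^{-1}$ is the exponential of an operator of norm $O(t_0)$, and it fixes $E_Ug$. Thus $h-g=(Q_U^{-1}-I)(g-E_Ug)$, and by~\eqref{eq:ES},
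\[ \|h-g\|^2\ll t_0^2\,\|g-E_Ug\|^2\le t_0^2\sum_{G'\subset U}b_{G'}. \]
Together with~\eqref{eq:forh} and the triangle inequality, this yields
\begin{equation}\label{eq:regular}
b_G\ll a_G+t_0^2\sum_{G'\subset U(G)}b_{G'}.
\end{equation}

The groups are disjoint, so each $z\in Z_1$ occurs in~\eqref{eq:singular} at most once. Adding the bounds for all groups gives
\[ \sum_Gb_G\ll\sum_Ga_G+|Z_0|\,\Phi+\Inf_f(Z_1)+t_0^2\sum_Gb_G. \]
If $t_0$ is small enough, the last term can be absorbed into the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Fix $t\le t_0$ and let $\psi(u)=\Phi(u,(t-u)/C_1)$ for $u\in[0,t]$. By~\eqref{eq:derivatives} and Lemma~\ref{lem:differential},
\[ \psi'(u)=-\sum_Ga_G+C_1^{-1}\sum_Gb_G\le|Z_0|\,\psi(u)+\Inf_f(Z_1). \]
Gr\"onwall's inequality gives $\psi(t)\le e^{|Z_0|t}(\psi(0)+t\Inf_f(Z_1))$, and $\psi(t)=\ip{f}{e^{-tA}f}$.

The Walsh function indexed by $S\subset V$ is an eigenfunction of $B$. Its eigenvalue is the number of groups that meet $S$, which is at least $|S|/3$. Hence $\psi(0)=\ip{f}{e^{-tB/C_1}f}\le\ip{f}{N_{t/(3C_1)}f}$, and we can take $C_0=3C_1$.
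\end{proof}

\subsection{Reduction to groupings}\label{sub:kernel}
Let $K$ be doubly stochastic with zero diagonal. For local functions $h$, the invariance of $\P$ gives
\[ \ip{h}{-Lh}=\Dir(h):=\frac14\sum_{x,y}K(x,y)\,\|h-h^{xy}\|^2. \]
Local functions form a core for $L$ in $L^2(\P)$~\cite[Chaps.~I, IV]{Liggett}. By Fatou's lemma, it follows that $\ip{h}{-Lh}\ge\Dir(h)$ for every $h$ in the domain of $L$. The next proof uses the standard variational bound on a resolvent in terms of the Dirichlet form; see for example~\cite{LQSY}.

\begin{prop}\label{prop:resolvent}
Suppose that $f$ depends only on the bits in a finite set $V$. Then for all $\lambda>0$,
\[ \int_0^\infty e^{-\lambda t}\ip{f}{P_tf}\,dt\le\sup_\G\int_0^\infty e^{-\lambda t}\ip{f}{e^{-tA_\G/36}f}\,dt, \]
where the supremum is over all groupings of $V$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:birkhoff}, there is a random injection $\tau:V\to\I$ such that $\tau x=y$ with probability $K(x,y)$. Denote expectation over $\tau$ by $\mathbf E$. Almost surely $\tau$ has no fixed point. Therefore each component of the graph with edges $\{x,\tau x\}$, $x\in V$, is a path or a cycle with at least two vertices. Cutting the components into paths with two or three vertices produces a random grouping $\G$ of $V$.

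Any permutation of such a path is a product of at most three exchanges along its edges. So for every $h\in L^2(\P)$,
\[ \ip{h}{A_\G h}=\sum_{G\in\G}\|h-S_Gh\|^2\le9\sum_{x\in V}\|h-h^{x,\tau x}\|^2, \]
and consequently $\mathbf E\ip{h}{A_\G h}\le36\,\Dir(h)$.

Now take $h=(\lambda-L)^{-1}f$ and let $M_\G=\lambda+A_\G/36$. Then
\[ \ip{f}{h}=\lambda\|h\|^2+\ip{h}{-Lh}\ge\mathbf E\ip{h}{M_\G h}. \]
Since $M_\G$ is bounded, self-adjoint and positive definite,
\[ \ip{f}{h}\le\mathbf E\big[2\ip{f}{h}-\ip{h}{M_\G h}\big]\le\mathbf E\ip{f}{M_\G^{-1}f}. \]
Writing both resolvents as Laplace transforms gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:pfmain}
We use the usual graphical construction. For each ordered pair $(x,y)$, arrows from $x$ to $y$ appear according to an independent Poisson process of rate $K(x,y)$. An arrow exchanges the two states if $x$ is open and $y$ is closed, and otherwise does nothing. Each bit sends arrows at total rate one and receives them at total rate one.

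By stationarity, it suffices to show that $\dim_H(\Exc\cap[0,1])=1-\beta$ almost surely. This implies that $\Exc\neq\emptyset$, because $\beta<1$. Let $\Exc_0$ be the set of times in $[0,1]$ at which the cluster of the origin is infinite.

\begin{proof}[Lower bound]
Fix $\beta<\beta'<1$ and $0<\gamma<1-\beta'$. Theorem~\ref{thm:comparison}, Lemma~\ref{lem:iid}(i) and Lemma~\ref{lem:boundary}(i) show that, uniformly over groupings,
\[ \ip{f_R}{e^{-tA}f_R}\ll(1+t^{-\beta'})\,\alpha_1(R)^2 \]
for $t\le t_0$. The left-hand side decreases in $t$, so the bound holds for all $t>0$. By Proposition~\ref{prop:resolvent},
\[ \int_0^\infty e^{-\lambda t}\ip{f_R}{P_tf_R}\,dt\ll\lambda^{\beta'-1}\alpha_1(R)^2\qquad\text{for }\lambda\ge1. \]
We have $\ip{f_R}{P_tf_R}\ge0$, and $t^{-\gamma}\ll\int_1^\infty\lambda^{\gamma-1}e^{-\lambda t}\,d\lambda$ for $0<t\le1$. Hence
\begin{equation}\label{eq:energy}
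\int_0^1t^{-\gamma}\ip{f_R}{P_tf_R}\,dt\ll\alpha_1(R)^2\int_1^\infty\lambda^{\gamma+\beta'-2}\,d\lambda\ll\alpha_1(R)^2.
\end{equation}

From here we follow the second moment argument of~\cite[Sect.~6]{SS}. For integer $R$, consider the random measure $m_R(dt)=\alpha_1(R)^{-1}f_R(\omega_t)\,dt$ on $[0,1]$ and its energy
\[ J_R=\iint|t-s|^{-\gamma}\,m_R(ds)\,m_R(dt). \]
The mass of $m_R$ has mean $1$, and its square is at most $J_R$. By~\eqref{eq:energy}, $\E J_R\le C$ with $C$ independent of $R$. The Paley--Zygmund and Markov inequalities show that, with probability at least $1/(8C)$, we have both $m_R([0,1])\ge\frac12$ and $J_R\le8C^2$. With probability at least $1/(8C)$ this happens for infinitely many $R$.

On that event, a subsequence of $m_R$ converges weakly to a nonzero measure $m$ of finite $\gamma$-energy. Since $f_R$ decreases in $R$, the measure $m$ is carried by
\[ F=\bigcap_R\overline{\{t\in[0,1]:f_R(\omega_t)=1\}}. \]
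Each function $t\mapsto f_R(\omega_t)$ has finitely many jumps in $[0,1]$, so $F\setminus\Exc_0$ is countable. As $m$ has no atoms, it is carried by $\Exc_0$. Frostman's criterion now gives $\dim_H\Exc_0\ge\gamma$ with positive probability.

It remains to apply a zero-one law, as in~\cite{GV}. Up to a countable set, $\Exc\cap[0,1]$ is a countable union of random compact sets like $F$, so its dimension is a random variable. Suppose that we alter finitely many of the initial states and Poisson processes. An arrow that is present in both systems does not increase the number of bits at which they disagree, and any other arrow increases it by at most two. So for each $t\le1$ the configuration $\omega_t$ is altered in finitely many bits, which does not affect the existence of an infinite cluster. By Kolmogorov's zero-one law, $\dim_H(\Exc\cap[0,1])$ is almost surely constant. This constant is at least $\gamma$, and $\gamma$ can be taken arbitrarily close to $1-\beta$.
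\end{proof}

\begin{proof}[Upper bound]
This is the first moment argument of~\cite{SS,GV}. A bit can be open at some time in $[0,\eps]$ only if it is open at time $0$ or receives an arrow during $[0,\eps]$. These events are independent for different bits, and have probability $1-\frac12e^{-\eps}\le\frac12+\eps$. By stationarity, $\Exc_0$ meets any given interval of length $\eps$ with probability at most $\theta(\frac12+\eps)$.

Let $\delta>0$ and choose $\eps_j\to0$ with $\theta(\frac12+\eps_j)\le\eps_j^{\beta-\delta}$. Then $\Exc_0$ is covered by a random number $n_j$ of intervals of length $\eps_j$, where $\E n_j\ll\eps_j^{\beta-\delta-1}$. By Fatou's lemma, $\liminf_jn_j\eps_j^{1-\beta+2\delta}=0$ almost surely, so $\dim_H\Exc_0\le1-\beta+2\delta$. The same bound holds with any vertex in place of the origin, and there are countably many vertices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crossing}}\label{sub:pfcross}
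Let $\bar c_n=c_n-\E c_n$ and $\rho_n(t)=\ip{\bar c_n}{P_t\bar c_n}$, where $P_t$ is the semigroup of $K_n$. Since $K_n$ is symmetric, $P_t$ is self-adjoint. Thus $\rho_n$ is nonnegative and nonincreasing.

Suppose first that $t_nI_n\to\infty$. As $I_n\to\infty$, we may decrease $t_n$ and assume also that $t_n\to0$. Proposition~\ref{prop:resolvent} with $\lambda=1/t_n$ gives
\[ (1-e^{-1})\rho_n(t_n)\le\int_0^\infty e^{-u}\rho_n(ut_n)\,du\le\sup_\G\int_0^\infty e^{-u}\ip{\bar c_n}{e^{-ut_nA_\G/36}\bar c_n}\,du. \]
Fix $u>0$ and put $t=ut_n/36$, so that $t\le t_0$ for large $n$. Apply Theorem~\ref{thm:comparison} to $c_n$ with $Z_0=\emptyset$, and subtract $(\E c_n)^2$ from both sides. By Lemma~\ref{lem:boundary}(ii),
\[ \ip{\bar c_n}{e^{-tA_\G}\bar c_n}\le\ip{\bar c_n}{N_{t/C_0}\bar c_n}+O(t) \]
uniformly in $\G$. The right-hand side tends to $0$ by Lemma~\ref{lem:iid}(ii). The left-hand side is always at most $1$, so dominated convergence gives $\rho_n(t_n)\to0$.

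For the converse, note that $\|c_n-c_n^{xy}\|^2\le\|\nabla_xc_n\|^2+\|\nabla_yc_n\|^2$, and hence $\Dir(c_n)\le I_n/2$. Jensen's inequality for the spectral measure of $\bar c_n$ gives
\[ \rho_n(t)\ge\Var(c_n)\exp\Big(-\frac{tI_n}{2\Var(c_n)}\Big). \]
By the Russo--Seymour--Welsh theorem, $\Var(c_n)$ is bounded away from $0$. So $\rho_n(t_n)$ stays away from $0$ along any subsequence on which $t_nI_n$ is bounded.\qed

\section{Local modifications of connection events}\label{sec:local}
Our aim here is Proposition~\ref{prop:exchange}. Exchanging $x$ and $y$ has the same effect on $f$ as flipping $x$, provided that the two states differ and the surroundings of $y$ make it irrelevant. We show that this situation can be arranged by a bounded modification. Rerouting lemmas of this kind go back to~\cite{AG}. Balister, Bollob\'as \& Riordan~\cite{BBR} pointed out that they are delicate for site percolation, so we give the details: for $\T$ in Subsection~\ref{sub:tri} and for $\Z^2$ in Subsection~\ref{sub:sq}.

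Fix a connection event $f$.

\begin{defn}
A site $y$ of $\T$ is \emph{screened} if its open neighbours form an arc of the hexagon around $y$, possibly empty or the whole hexagon. An edge $y$ of $\Z^2$ is \emph{screened} if one of its endpoints meets no other open edge, or if the other three sides of some face containing $y$ are open.
\end{defn}

Whether $y$ is screened depends only on the bits in $H_1(y)\setminus\{y\}$. It is screened whenever these bits are all open or all closed. A regular screened bit is not pivotal: a simple open path from $\Sigma$ to $\Sigma'$ either cannot use it or can be diverted around it.

\begin{lemma}\label{lem:reroute}
Let $x$ be regular, and suppose that $H_1(x)$ is pivotal for $\omega$.
\begin{enumerate}
\item There is a configuration, equal to $\omega$ outside $H_4(x)$, for which $x$ is pivotal.
\item Let $y\ne x$ with $d(x,y)\le6$. There is a configuration, equal to $\omega$ outside $H_9(x)$, for which $x$ is pivotal and $y$ is screened for both states of $x$.
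\end{enumerate}
\end{lemma}

In the proof we take $k=4$ for (i) and $k=9$ for (ii), and abbreviate $H_j=H_j(x)$. Let $\omega^1$ and $\omega^0$ be obtained from $\omega$ by opening and closing $H_1$, respectively. Fix a simple path $\pi$ from $\Sigma$ to $\Sigma'$ that is open in $\omega^1$. Since $f(\omega^0)=0$, this path uses a bit of $H_1$.

\subsection{The triangular lattice}\label{sub:tri}
Write $\partial H_j=H_j\setminus H_{j-1}$. This is an induced cycle with $6j$ sites and six corners.

\begin{proof}[Proof of Lemma~\ref{lem:reroute} for $\T$]
Let $a$ and $b$ be the first and last sites of $\pi$ in $H_k$. Both lie in $\partial H_k$. Let $\omega^*$ be obtained from $\omega$ by closing all the sites of $H_k$ except $a$ and $b$. In $\omega^*$, the site $a$ is connected to $\Sigma$ and $b$ is connected to $\Sigma'$. Since $\omega^*\le\omega^0$, we have $f(\omega^*)=0$. In particular, $a$ and $b$ are distinct and not adjacent.

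We claim that $a$ and $b$ have neighbours $a',b'\in\partial H_{k-1}$ that are distinct and not adjacent. A site of $\partial H_k$ has one neighbour in $\partial H_{k-1}$ if it is a corner, and two adjacent ones otherwise. If the claim failed, all the neighbours of $a$ and $b$ in $\partial H_{k-1}$ would lie in a single pair $\{c,c'\}$ of adjacent sites. At most two sites of $\partial H_k$ have all their inner neighbours in $\{c,c'\}$. One is the common neighbour of $c$ and $c'$. The other, which exists only if $c$ or $c'$ is a corner, is the corresponding corner of $\partial H_k$. These two sites are adjacent, which is a contradiction.

The sites $a'$ and $b'$ divide the cycle $\partial H_{k-1}$ into two arcs. Let $u$ be an interior site of the shorter arc (of either arc if the lengths are equal). Its reflection $\bar u$ in $x$ is an interior site of the other arc. So $\partial H_{k-1}\setminus\{u,\bar u\}$ consists of two arcs that are reflections of each other, one containing $a'$ and the other $b'$.

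There are three lattice lines through $x$. Choose one of them, $\ell$, that does not contain $u$ and, in case (ii), does not contain $y$. Then $\ell$ meets each of the two arcs in one corner. Define $\omega'$ from $\omega^*$ by opening the two arcs and the sites of $\ell\cap H_{k-2}$.

The newly opened sites other than $x$ form two connected sets $\Gamma_a\ni a'$ and $\Gamma_b\ni b'$. Each consists of an arc and the half of $\ell$ that leads to it. We check that these sets are not adjacent to each other. The two arcs are not adjacent because the cycle is induced, and the two halves of $\ell$ are at distance $2$. The neighbours in $\partial H_{k-1}$ of a half of $\ell$ are its own corner and the two sites next to that corner. Each of these lies in the same arc as the corner or belongs to $\{u,\bar u\}$.

Similarly, every neighbour of $a$ in $H_{k-1}$ is equal to $a'$ or next to $a'$ on the cycle, so $a$ is not adjacent to $\Gamma_b$. For the same reason $b$ is not adjacent to $\Gamma_a$. The only open sites of $\partial H_k$ are $a$ and $b$.

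If $x$ is closed, then $\Gamma_a$ and $\Gamma_b$ are therefore dead ends, attached to $a$ and $b$ respectively, and $f=f(\omega^*)=0$. If $x$ is open, then it joins $\Gamma_a$ to $\Gamma_b$ and $f=1$. So $x$ is pivotal for $\omega'$.

In case (ii), the neighbours of $y$ lie in $H_7=H_{k-2}$, where all open sites belong to $\ell$. Since $y\notin\ell$, the line $\ell$ contains either no neighbour of $y$ or two adjacent ones. Hence $y$ is screened, whatever the state of $x$.
\end{proof}

\subsection{The square lattice}\label{sub:sq}
\begin{proof}[Proof of Lemma~\ref{lem:reroute} for $\Z^2$]
Write $\Lambda=\Lambda_k(x)$. Let $a$ and $b$ be the first and last vertices of $\pi$ in $\Lambda$. Let $e_a$ be the edge by which $\pi$ arrives at $a$, and $e_b$ the edge by which it leaves $b$. Define $\omega^*$ from $\omega$ by closing all the edges of $H_k$ except $e_a$ and $e_b$. In $\omega^*$, the vertex $a$ is connected to $\Sigma$ and $b$ is connected to $\Sigma'$. Again $\omega^*\le\omega^0$, so $f(\omega^*)=0$ and $a\ne b$.

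In case (i), let $\Lambda'=\Lambda$. In case (ii), choose an endpoint $w$ of $y$ that is not an endpoint of $x$, and let $\Lambda'=\Lambda\setminus\{w\}$. Note that $w\in\Lambda_{k-2}(x)$. In both cases the unit squares with all their vertices in $\Lambda'$ cover $\Lambda'$, and any two are linked by a chain of such squares sharing sides. Hence the graph induced on $\Lambda'$ is $2$-connected.

By Menger's theorem, this graph contains two vertex-disjoint paths from $\{a,b\}$ to the two endpoints of $x$. Define $\omega'$ from $\omega^*$ by opening the edges of these paths. If $x$ is closed, then both paths are dead ends and $f=0$. If $x$ is open, then $f=1$. So $x$ is pivotal for $\omega'$.

In case (ii), every edge at $w$ is closed in $\omega'$, and $x$ is not one of these edges. Hence $y$ is screened for both states of $x$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exchange}}
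Let $\mathcal C$ be the set of $\zeta\in\{0,1\}^U$ in which $y$ is screened for both states of $x$. Let $\mathcal C'$ be the set of $\zeta$ in which $x$ is screened for both states of $y$. These sets do not depend on the configuration outside $U$. We claim that for all $\zeta_0$ and $\xi$,
\begin{equation}\label{eq:pointwise}
0\le\nabla_xf(\zeta_0,\xi)\le\sum_{\zeta\in\mathcal C}\nabla_xf(\zeta,\xi)+\sum_{\zeta\in\mathcal C'}\nabla_yf(\zeta,\xi).
\end{equation}
Since $f$ is increasing, every term is $0$ or $1$. So we may assume that $x$ is pivotal for $\omega=(\zeta_0,\xi)$, and we have to find one nonzero term on the right.

If $d(x,y)\le6$, then Lemma~\ref{lem:reroute}(ii) provides a nonzero term in the first sum.

Suppose that $d(x,y)\ge7$. Then $H_4(x)\cap H_1(y)$ and $H_4(y)\cap H_1(x)$ are empty. Opening both $H_1(x)$ and $H_1(y)$ in $\omega$ gives $f=1$, and closing both gives $f=0$. Let $\tilde\omega$ be obtained from $\omega$ by opening $H_1(x)$ and closing $H_1(y)$.
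\begin{itemize}
\item If $f(\tilde\omega)=1$, then $H_1(x)$ is pivotal for $\tilde\omega$. Lemma~\ref{lem:reroute}(i) makes $x$ pivotal while leaving $H_1(y)$ closed. This gives a nonzero term in the first sum.
\item If $f(\tilde\omega)=0$, then $H_1(y)$ is pivotal for $\tilde\omega$. Lemma~\ref{lem:reroute}(i), applied at $y$, makes $y$ pivotal while leaving $H_1(x)$ open. This gives a nonzero term in the second sum.
\end{itemize}
All of these modifications take place inside $U$, so~\eqref{eq:pointwise} is proved.

The inequality~\eqref{eq:pointwise} is linear in $f$. Integrating it with respect to $m$ gives
\[ |\nabla_xh(\zeta_0)|\le\sum_{\zeta\in\mathcal C}\nabla_xh(\zeta)+\sum_{\zeta\in\mathcal C'}\nabla_yh(\zeta). \]
Let $\zeta\in\mathcal C$, and let $\zeta^{ij}$ be $\zeta$ with $x$ set to $i$ and $y$ set to $j$. Since $y$ is regular and screened, $f(\zeta^{ij},\xi)$ does not depend on $j$ for any $\xi$. The same is then true of $h(\zeta^{ij})$, and so
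\[ \nabla_xh(\zeta)=h(\zeta^{10})-h(\zeta^{01})\le\max|h-h^{xy}|. \]
By symmetry, $\nabla_yh(\zeta)\le\max|h-h^{xy}|$ for $\zeta\in\mathcal C'$. The two sums have at most $2^{|U|+1}$ terms in total, which proves the proposition.\qed

\section{Examples}\label{sec:examples}
We describe three classes of kernels to which the theorems apply.

\subsection{Pairings}\label{sub:pairings}
Let $\iota:\I\to\I$ be any involution without fixed points, and set $K(x,\iota x)=1$. Example~\ref{exa:domino} is of this form. So is the dynamics on $\Z^2$ that exchanges the two edges based at each vertex.

Let $\mathcal F$ be the $\sigma$-algebra generated by the conserved quantities $\omega(x)+\omega(\iota x)$. Given $\mathcal F$, the pairs with equal states are frozen and the remaining pairs flip independently. By Theorem~\ref{thm:symmetric} and Fubini's theorem, this dynamics has exceptional times of dimension $1-\beta$ for almost every value of the conserved quantities.

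Moreover, $\E[c_n\mid\mathcal F]$ is invariant under $P_t$, so its variance is at most $\Cov(c_n(\omega_0),c_n(\omega_1))$. Theorem~\ref{thm:crossing} shows that
\[ \sup_\iota\Var\big(\E[c_n\mid\mathcal F]\big)\to0 . \]
In other words, however the bits are paired, the numbers of open bits in the pairs carry asymptotically no information about the crossing.

\subsection{Random walk kernels}
The kernels considered in~\cite{GV} include the nearest-neighbour kernel and $K(x,y)\propto|x-y|^{-2-a}$ for $a>0$. Theorem~\ref{thm:symmetric} gives the dimension $31/36$ on $\T$ for the former, and for the latter at every value of $a$.

\subsection{Driven dynamics}
Let $e$ be a nonzero translation of the lattice and set $K(x,x+e)=1$. The configuration then evolves as a family of independent totally asymmetric exclusion processes along parallel lines. This kernel is doubly stochastic, so Theorem~\ref{thm:main} applies. The same holds with any permutation of $\I$ without fixed points in place of the translation.

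\appendix
\section{A Birkhoff theorem for injections}
The following consequence of the Birkhoff--von Neumann theorem was used in Proposition~\ref{prop:resolvent}. A version for infinite doubly stochastic matrices is due to R\'ev\'esz~\cite{Revesz}. We include the short proof of the case that we need.

\begin{lemma}\label{lem:birkhoff}
Let $V$ be finite and let $\I$ be countable. Let $(K(x,y))_{x\in V,\,y\in\I}$ be a nonnegative matrix whose rows sum to $1$ and whose columns sum to at most $1$. Then there is a random injection $\tau:V\to\I$ such that $\tau x=y$ with probability $K(x,y)$, for all $x$ and $y$.
\end{lemma}
\begin{proof}
Suppose first that $\I$ is finite. Then $|V|\le|\I|$, and we can add $|\I|-|V|$ identical rows to obtain a doubly stochastic matrix. This matrix is a convex combination of permutation matrices. Restricting the resulting random bijection to $V$ gives $\tau$.

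In general, let $W\subset\I$ be finite. Replace the columns outside $W$ by one new column for each $x\in V$, whose only nonzero entry is $\sum_{y\notin W}K(x,y)$, in row $x$. The finite case gives a random injection $\tau_W$ such that $\tau_Wx=y$ with probability $K(x,y)$ for all $y\in W$. As $W$ increases to $\I$, the law of each $\tau_Wx$ converges in total variation to $K(x,\cdot)$. The laws of $\tau_W$ are therefore tight, and any limit point is the law of a random injection with the required marginals.
\end{proof}

\begin{thebibliography}{LQSY04}
\bibitem[AG91]{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \textit{J. Stat. Phys.} 63:817--835, 1991.
\bibitem[BBR14]{BBR} P.~Balister, B.~Bollob\'as and O.~Riordan. Essential enhancements revisited. arXiv:1402.0834, 2014.
\bibitem[BGS13]{BGS} E.~I.~Broman, C.~Garban and J.~E.~Steif. Exclusion sensitivity of Boolean functions. \textit{Probab. Theory Related Fields} 155:621--663, 2013.
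\bibitem[BK85]{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \textit{J. Appl. Probab.} 22:556--569, 1985.
\bibitem[BKS99]{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \textit{Publ. Math. IH\'ES} 90:5--43, 1999.
\bibitem[GPS10]{GPS} C.~Garban, G.~Pete and O.~Schramm. The Fourier spectrum of critical percolation. \textit{Acta Math.} 205:19--104, 2010.
\bibitem[GV19]{GV} C.~Garban and H.~Vanneuville. Exceptional times for percolation under exclusion dynamics. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 52:1--57, 2019. arXiv:1605.04766.
\bibitem[HPS97]{HPS} O.~H\"aggstr\"om, Y.~Peres and J.~E.~Steif. Dynamical percolation. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 33:497--528, 1997.
\bibitem[Kes87]{Kesten} H.~Kesten. Scaling relations for 2D-percolation. \textit{Comm. Math. Phys.} 109:109--156, 1987.
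\bibitem[KZ87]{KZ} H.~Kesten and Y.~Zhang. Strict inequalities for some critical exponents in two-dimensional percolation. \textit{J. Stat. Phys.} 46:1031--1055, 1987.
\bibitem[Lig85]{Liggett} T.~M.~Liggett. \textit{Interacting Particle Systems}. Springer, 1985.
\bibitem[LQSY04]{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T.~Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \textit{Comm. Math. Phys.} 244:455--481, 2004.
\bibitem[LSW02]{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner. One-arm exponent for critical 2D percolation. \textit{Electron. J. Probab.} 7, no.~2, 2002.
\bibitem[Men87]{Menshikov} M.~V.~Menshikov. Quantitative estimates and rigorous inequalities for critical points of a graph and its subgraphs. \textit{Theory Probab. Appl.} 32:544--547, 1987.
\bibitem[Nol08]{Nolin} P.~Nolin. Near-critical percolation in two dimensions. \textit{Electron. J. Probab.} 13:1562--1623, 2008.
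\bibitem[R\'ev62]{Revesz} P.~R\'ev\'esz. A probabilistic solution of problem 111 of G.~Birkhoff. \textit{Acta Math. Acad. Sci. Hungar.} 13:187--198, 1962.
\bibitem[SS10]{SS} O.~Schramm and J.~E.~Steif. Quantitative noise sensitivity and exceptional times for percolation. \textit{Ann. of Math.} 171:619--672, 2010.
\bibitem[SW01]{SW} S.~Smirnov and W.~Werner. Critical exponents for two-dimensional percolation. \textit{Math. Res. Lett.} 8:729--744, 2001.
\bibitem[TV23]{TV} V.~Tassion and H.~Vanneuville. Noise sensitivity of percolation via differential inequalities. \textit{Proc. Lond. Math. Soc.} 126:1063--1091, 2023.
\end{thebibliography}
\end{document}
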